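\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\bf\Large Distortion and coefficients of multivalent functions:\\
Goodman's conjecture up to an absolute constant
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\small\textbf{Abstract.} We prove that the bound conjectured by Goodman for the $n$th Taylor coefficient of a $p$-valent function in the disk holds, for all $p$ and $n$, up to one absolute constant factor. To the same accuracy we find the best constants in the growth, distortion and coefficient theorems for such functions.
\end{quote}

\section{Introduction}

Distortion estimates for maps with a given number of sheets are a classical part of the theory of multivalent functions. For finite Blaschke products whose critical values lie in a given disk, the sharp estimate was found by Dubinin [6], using symmetrization on Riemann surfaces [5]. If the map need not be proper and nothing is known about its critical values, one arrives at the class of all {\it $p$-valent} functions
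$$f(z)=\sum_{n=1}^\infty a_nz^n,\qquad z\in U:=\{z:|z|<1\},$$
that is, holomorphic functions taking no value more than $p$ times. Cartwright [4] and Biernacki [2] showed that the first $p$ coefficients control such a function:
\begin{equation}\label{classical}
|f(z)|\le \frac{A_1(p)\,\mu_p}{(1-|z|)^{2p}},\qquad
|a_n|\le A_2(p)\,\mu_p\, n^{2p-1}\quad(n>p),
\end{equation}
where $\mu_p=\max_{k\le p}|a_k|$. In 1948 Goodman [7] conjectured that for $n>p$
\begin{equation}\label{goodman}
|a_n|\le\sum_{k=1}^pD(p,k,n)|a_k|,\qquad
D(p,k,n)=\frac{2k\,(n+p)!}{(p+k)!\,(p-k)!\,(n-p-1)!\,(n^2-k^2)}.
\end{equation}
This is the principal coefficient problem for multivalent functions (see [8, 10]). For $p=1$ it is the Bieberbach conjecture, proved by Littlewood [15] up to the factor $e$ and by de Branges [3] in full.

For $p\ge2$ the conjecture has been verified for typically real functions of order $p$ [9], for certain close-to-convex functions [14, 16] and for powers of univalent functions [18]. For polynomials of univalent functions it was reduced to other coefficient problems in [17, 10]. For the whole class, the length--area method gives estimates of the form \eqref{classical} (see [12, 13]). They assign the same weight to $a_1,\dots,a_p$, whereas the weights in \eqref{goodman} can differ by factors exponentially large in $p$. As far as we know, \eqref{goodman} has not been established for the whole class with any extra factor independent of $p$. The aim of this paper is to do so.

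We first describe the presumed extremal functions. Let $K(z)=z/(1-z)^2$ be the Koebe function, and put
$$B_n=\binom{n+p-1}{2p-1},\qquad \gamma_k=\frac kp\binom{2p}{p-k}.$$
Then $K^p=\sum_{n\ge p}B_nz^n$ and
\begin{equation}\label{factor}
D(p,k,n)=B_n\,\gamma_k\,\frac{n^2-p^2}{n^2-k^2}.
\end{equation}
Given $b_1,\dots,b_p\ge0$, there is a unique polynomial $P$ of degree at most $p$ for which
\begin{equation}\label{extremal}
P(K(z))=\sum_{k=1}^p(-1)^{p-k}b_kz^k+O(z^{p+1}).
\end{equation}
Unless it vanishes identically, this function is $p$-valent, and its $n$th coefficient equals $\sum_kD(p,k,n)b_k$ for every $n>p$ [7, 9]. Our main result is the following.

\begin{theorem}
There is an absolute constant $C$ such that, for every $p\ge1$, every $p$-valent function $f(z)=\sum_{n\ge1}a_nz^n$ in $U$ and every $n>p$,
\begin{equation}\label{main}
|a_n|\le C\sum_{k=1}^pD(p,k,n)|a_k|.
\end{equation}
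\end{theorem}

By \eqref{extremal}, the theorem determines the largest possible value of $|a_n|$ up to an absolute factor, for any prescribed moduli $|a_1|,\dots,|a_p|$. The constant is effective, but we do not compute it, and we do not prove the conjectured value $C=1$.

In Section 2 we embed the Riemann surface of the inverse function in a closed surface and prove an estimate that does not depend on its genus. In Section 3 symmetrization is used to construct two functions $\Phi$ and $\Phi_*$, which replace $1/K$ and $4+1/K$ on this surface. Theorem 1.1 is proved in Section 4, and Section 5 contains corollaries. The letters $C$ and $c$ denote positive absolute constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. We write $T=\partial U$ and $M(r)=(1+r)^2/r$.

\section{Riemann surfaces and potentials}

In Sections 2--4 we assume that $p\ge2$ and that $f$ is holomorphic and $p$-valent in a disk $|z|<R$, $R>1$. Theorem 1.1 follows from this case by considering $f(tz)$ and letting $t\uparrow1$, and from Littlewood's theorem for $p=1$.

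\begin{lemma}
A neighbourhood of $\overline U$ can be conformally embedded in a compact connected Riemann surface $\mathscr R$ so that $f$ extends to a meromorphic function $F$ on $\mathscr R$ with a single pole $Q$, of order $p$.
\end{lemma}
{\bf Proof.} Fix $1<R_1<R_2<R$. Triangulate the $w$-sphere so that $\infty$ and the critical values of $f$ in $|z|\le R_2$ are vertices, and the triangles at $\infty$ do not meet $f(\{|z|\le R_2\})$. Take the other triangles so small that every component of the preimage of a closed triangle which meets $|z|\le R_1$ lies in $|z|<R_2$.

By a sheet we mean a component of the preimage of an open triangle which meets $|z|<R_1$. Each sheet is mapped conformally onto its triangle, so at most $p$ sheets lie over each triangle. Take $p$ copies of every triangle and identify the sheets with distinct copies. Along each edge, glue the copies of the two adjacent triangles in pairs. Two sheets are paired if they have a common boundary arc over this edge which meets $|z|<R_1$, and the remaining copies are paired arbitrarily. Nothing is prescribed along the edges ending at $\infty$. We may therefore arrange that a circuit around $\infty$ permutes the $p$ copies cyclically.

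Filling in the points over the vertices gives a compact connected surface $\mathscr R$, and $F$ is its projection. The disk $|z|<R_1$, with finitely many points removed, is embedded in $\mathscr R$. The embedding extends holomorphically to these points and remains injective because it is open. The lemma is proved.

\medskip
We identify $\overline U$ with its image and write $O$ for the origin. For $P\ne O$, let $v_P$ be the function harmonic on $\mathscr R\setminus\{O,P\}$ such that $v_P+\log|z|\to0$ at $O$ and $v_P-\log|t|$ is bounded at $P$, where $t$ is a local parameter vanishing at $P$. Green's formula gives $v_P(P')=v_{P'}(P)$. The flux of $x=v_P$, or of $x=v_P-v_{P'}$ with $P\ne P'$, through each of its level sets equals $2\pi$. Hence
\begin{equation}\label{flux}
\int_{\{a<x<b\}}|\nabla x|^2\,dA=2\pi(b-a).
\end{equation}

For a probability measure $\nu$ with compact support in $\mathscr R\setminus\{O\}$, put $v_\nu=\int v_P\,d\nu(P)$. This function is subharmonic on $\mathscr R\setminus\{O\}$ and has Riesz measure $\nu$. If $\nu(U)=0$, then $v_\nu=\log|\Phi_\nu|$ in $U$, where $\Phi_\nu(z)=1/z+\cdots$ is holomorphic and has no zeros in $U\setminus\{0\}$. We write $\Phi$ for the function corresponding to the unit mass at $Q$.

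\begin{lemma}
If $x=v_P-v_{P'}$ and $\zeta\in U$, then
$$\int_U\frac{|\nabla x(z)|}{|1-\overline\zeta z|^2}\,dA(z)\le\frac C{1-|\zeta|^2}.$$
\end{lemma}
{\bf Proof.} We use only the upper bound given by \eqref{flux} for integrals over subsets of $U$. This bound is preserved by automorphisms of $U$, so we may take $\zeta=0$. Let $a$ be a median of $x$ on $U$, and put
$$y={\rm sgn}(x-a)\bigl((1+|x-a|)^{1/4}-1\bigr).$$
By \eqref{flux}, $\int_U|\nabla y|^2dA\le C\int_{-\infty}^\infty(1+|t|)^{-3/2}dt\le C$. Since $y$ has median zero, the Sobolev--Poincar\'e inequality gives $\int_U|y|^6dA\le C$. It remains to apply the Cauchy--Schwarz inequality to $|\nabla x|=4(1+|y|)^3|\nabla y|$. The lemma is proved.

\medskip
The function $\Phi$ need not be single-valued on $\mathscr R$, although its modulus is. The next lemma deals with such functions. Its proof adapts the similarity principle of Bers and Vekua [19].

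\begin{lemma}
Let $Y$ be holomorphic in a neighbourhood of $\overline U$ except for a pole at $0$. Write $Y=H+\Pi$, where $\Pi$ is the principal part, and suppose that
$$\Pi(z)=\int\frac{d\mu(\zeta)}{z-\zeta},\qquad |z|\ge1,$$
for a complex measure $\mu$ with compact support in $U$. Suppose also that $\log|Y|$ extends from $U\setminus\{0\}$ to a subharmonic function $y$ on $\mathscr R\setminus\{O\}$, that $e^y$ is continuous, and that the Riesz measure of $y$ gives positive mass to $T$. Then
$$\max_{\overline U}|H|\le CN,\qquad N:=\int\frac{d|\mu|(\zeta)}{1-|\zeta|}.$$
\end{lemma}
{\bf Proof.} The function
$$V(z)=H(z)+\int\frac{\overline z\,d\mu(\zeta)}{1-\zeta\overline z}$$
is smooth on $\overline U$, coincides with $Y$ on $T$, and satisfies
\begin{equation}\label{dbar}
|V_{\overline z}|\le\int\frac{d|\mu|(\zeta)}{|1-\overline\zeta z|^2}.
\end{equation}
Define a continuous function $w$ on $\mathscr R$ by $w=|V|$ in $U$ and $w=e^y$ elsewhere. Put $m=\max w>0$ and $\Omega=\{w>m/e\}$. Let $q=V_{\overline z}/V$ in $\Omega\cap U$ and $q=0$ elsewhere.

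The distribution $4\,{\rm Re}\,q_z$ annihilates constants, so it equals $\Delta\varphi$ for a real function $\varphi$ on $\mathscr R$. This function is continuous because $q$ is bounded. Green's formula gives
$$\varphi(P)-\varphi(P')=-\frac2\pi\,{\rm Re}\int_Uq\,(v_P-v_{P'})_z\,dA.$$
By \eqref{dbar} and Lemma 2.2, the oscillation of $\varphi$ is at most $CN/m$.

We claim that $\log w-\varphi$ is subharmonic in $\Omega$. In $\Omega\cap U$ it is harmonic, since $\Delta\log|V|=4\,{\rm Re}\,q_z$ there. In $\Omega\setminus\overline U$ its Laplacian is $\Delta y$. Near a point of $\Omega\cap T$ we have $\log w=y+{\rm Re}\,\ell$, where $\ell=\log(V/Y)$ in $U$ and $\ell=0$ outside $U$. The function $\ell$ is Lipschitz and $\ell_{\overline z}=q$. Thus $\Delta(\log w-\varphi)=\Delta y$ near such a point as well, and the claim follows.

Suppose that the oscillation of $\varphi$ is less than $1$. Then every point at which $\log w-\varphi$ attains its maximum over $\mathscr R$ belongs to $\Omega$. The set of these points is both closed and open, so $\log w-\varphi$ is constant and $\Omega=\mathscr R$. It follows that $\Delta y=0$ near $T$, contrary to the hypothesis. Hence $m\le CN$. On $T$ we have $|H|\le m+|\Pi|\le m+N$, and the lemma is proved.

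\section{Symmetrization}

A function $g(z)=z+\cdots$ holomorphic in $U$ is {\it weakly univalent} [11] if, on every circle $|w|=\rho>0$, it either omits a value or takes each value exactly once. We use Baernstein's symmetrization theorem for this class.

\begin{lemma}[{\rm see [1]}]
If $g$ is weakly univalent, $\Psi$ is convex and nondecreasing, and $0<r<1$, then for either choice of sign
$$\int_0^{2\pi}\Psi(\pm\log|g(re^{i\theta})|)\,d\theta\le
\int_0^{2\pi}\Psi(\pm\log|K(re^{i\theta})|)\,d\theta.$$
In particular, $1/M(|z|)\le|g(z)|\le K(|z|)$.
\end{lemma}

For $P\notin U$, the function $g$ with $\log|g|=-v_P$ and $g'(0)=1$ is weakly univalent. Indeed, by the flux property the mean number of preimages of a point of the circle $|w|=\rho$ is at most $1$, and the number of preimages is lower semicontinuous. Thus Lemma 3.1 applies to $1/\Phi$. Averaging its pointwise bounds over $P$ gives
\begin{equation}\label{growth}
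1/K(|z|)\le|\Phi_\nu(z)|\le M(|z|)\qquad\mbox{whenever }\nu(U)=0.
\end{equation}

Next we compare energies on $\mathscr R$ and in $U$. For $1/2\le|\zeta|<1$, let $\lambda_\zeta$ be the uniform probability measure on the circle $|z-\zeta|=(1-|\zeta|)/4$. For convex combinations $\nu,\nu'$ of such measures, put
$$I(\nu,\nu')=-\int v_\nu\,d\nu',\qquad
J(\nu,\nu')=-\iint\log\bigl(|z-\zeta|\,|1-z\overline\zeta|\bigr)\,d\nu(z)\,d\nu'(\zeta).$$
Let $\nu_0$ be the uniform probability measure on $|z|=1/4$. Its potential $v_{\nu_0}$ equals $\log4$ outside this circle. By Dirichlet's principle,
\begin{equation}\label{dirichlet}
\sup_\varphi\left\{2\int\varphi\,d(\nu-\nu_0)-\frac1{2\pi}\int_{\mathscr R}|\nabla\varphi|^2dA\right\}
=I(\nu,\nu)+\log4,
\end{equation}
where $\varphi$ runs over the Lipschitz functions on $\mathscr R$. Replacing $\mathscr R$ by $U$ can only increase the supremum. The new supremum is computed with the Neumann function of $U$ and equals $J(\nu,\nu)+2\int\log|z|\,d\nu+\log4$. Consequently
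\begin{equation}\label{neumann}
I(\nu,\nu)\le J(\nu,\nu),\qquad
J(\lambda_\zeta,\lambda_\zeta)=\log\frac4{(1-|\zeta|)(1-|\zeta|^2)}.
\end{equation}
The function $h(z,\zeta)=v_\zeta(z)-\log|z-\zeta|$ is harmonic in each variable in $U\setminus\{0\}$. By the mean value property, \eqref{neumann} with $\nu=\lambda_\zeta$ gives
\begin{equation}\label{robin}
e^{h(\zeta,\zeta)}\ge1-|\zeta|^2,\qquad |\zeta|\ge1/2.
\end{equation}

Put $u=\log(1/|z|)$ in $U$ and $u=0$ on the rest of $\mathscr R$. The following function is the basis of our estimates:
$$\varrho=4\cosh u-e^{v_Q}.$$
If $\Phi=1/K$, then $\varrho=|4+\Phi|$ in $U$. In general, for $|z|=r<1$,
\begin{equation}\label{rho}
\varrho(z)=\frac{(1-r)^2}r+M(r)-|\Phi(z)|\ge(1-r)^2 .
\end{equation}
Outside $U$ we have $\varrho\ge0$ by the maximum principle.

\begin{lemma}
Let $0<s_1\le s_2\le1$. For $j=1,2$, let $|\zeta_j|\ge1/2$, $\sigma_j=1-|\zeta_j|$, $\lambda_j=\lambda_{\zeta_j}$, and suppose that $\varrho\le s_j$ on the support of $\lambda_j$. Then
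$$e^{-I(\lambda_1,\lambda_2)}+|\zeta_1-\zeta_2|^2\le C\,\frac{s_1^{1/2}s_2^{3/2}}{\sigma_1\sigma_2}.$$
\end{lemma}
{\bf Proof.} Put $E(s)=\int_{\{\varrho<s\}}|\nabla\varrho|^2dA$ for $0<s\le1$. Away from $O$, the function $\varrho$ is locally Lipschitz, $e^{v_Q}$ is subharmonic, and $\cosh u$ is continuously differentiable. Integration by parts therefore gives
$$E(s)=\int(s-\varrho)_+\,\Delta\varrho\le
\int_0^\infty4\cosh u\int_0^{2\pi}\bigl(s-\varrho(e^{-u+i\theta})\bigr)_+\,d\theta\,du.$$
For fixed $u$, the inner integrand is a convex nondecreasing function of $\log|\Phi|$. By Lemma 3.1, the inner integral does not decrease when $\Phi$ is replaced by $1/K$. This replaces $\varrho$ by $a^2+b^2$, where $a=2\sinh(u/2)$ and $b=2\cos(\theta/2)$. On the half-disk $a^2+b^2\le s$, $a>0$, we have $\cosh u\,du\,d\theta\le(1+Cs)\,da\,db$. Hence
$$E(s)\le\pi s^2(1+Cs),$$
and another integration by parts yields
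\begin{equation}\label{logenergy}
\frac1{2\pi}\int_s^1\frac{dE(t)}{t^2}\le\log\frac1s+C.
\end{equation}

We apply \eqref{dirichlet} with
$$\nu=\frac{\lambda_1+\lambda_2}2,\qquad
\varphi=\frac12\sum_{j=1}^2\log^+\frac1{\max(\varrho,s_j)}.$$
Put $L=\frac14\log(1/s_1)+\frac34\log(1/s_2)$. Then $\int\varphi\,d\nu\ge L$, while $\varphi=0$ on $|z|\le1/4$ by \eqref{rho}. Moreover, by \eqref{logenergy},
$$\frac1{2\pi}\int_{\mathscr R}|\nabla\varphi|^2dA
=\frac1{2\pi}\left(\frac14\int_{s_1}^1\frac{dE(t)}{t^2}+\frac34\int_{s_2}^1\frac{dE(t)}{t^2}\right)\le L+C.$$
Thus $J(\nu,\nu)\ge I(\nu,\nu)\ge L-C$. By \eqref{neumann}, both $I(\lambda_j,\lambda_j)$ and $J(\lambda_j,\lambda_j)$ are at most $\log(4/\sigma_j^2)$. Expanding the two quadratic forms, we obtain
$$\min\{I(\lambda_1,\lambda_2),J(\lambda_1,\lambda_2)\}\ge2L+\log(\sigma_1\sigma_2)-C.$$
Finally, $-J(\lambda_1,\lambda_2)\ge2\log|\zeta_1-\zeta_2|$ by subharmonicity and the inequality $|1-\zeta_1\overline\zeta_2|\ge|\zeta_1-\zeta_2|$. The lemma is proved.

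\begin{lemma}
There is a point $\zeta_*\in U$ with the following property. If $\nu_*$ is the harmonic measure on $T$ at $\zeta_*$, then $\Phi_*:=\Phi_{\nu_*}$ extends holomorphically across $T$, and
\begin{equation}\label{upper}
|\Phi_*(\zeta)|+|\zeta-\zeta_*|^2\le C\,\frac{\varrho(\zeta)^{3/2}}{1-|\zeta|},\qquad
\frac12\le|\zeta|\le1-\frac1{2\sqrt p},
\end{equation}
\begin{equation}\label{lower}
|\Phi(z)\Phi_*(z)|^{-1}\le C|z|K(|z|),\qquad0<|z|<1.
\end{equation}
\end{lemma}
{\bf Proof.} We first show that, for an absolute constant $C_0\ge1$,
\begin{equation}\label{harnack}
\varrho\le C_0\varrho(\zeta)\ \mbox{ on the support of }\lambda_\zeta,\quad
\mbox{if }|\zeta|\ge1/2\mbox{ and }\varrho(\zeta)\le1.
\end{equation}
Put $\sigma=1-|\zeta|$. By \eqref{growth}, the harmonic function $h_1=\log((4+9\sigma^2)/|\Phi|)$ is nonnegative in $|z-\zeta|<\sigma/2$. Since $|\Phi(\zeta)|\ge4-\varrho(\zeta)$ and $\sigma^2\le\varrho(\zeta)$, we have $h_1(\zeta)\le C\varrho(\zeta)$. On the support of $\lambda_\zeta$, Harnack's inequality gives $h_1\le3h_1(\zeta)$, and so
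$$\varrho\le4+18\sigma^2-(4+9\sigma^2)(1-h_1)\le C\varrho(\zeta).$$
This proves \eqref{harnack}.

Let $s$ be the minimum of $\varrho$ on $0<|z|\le1-1/(2\sqrt p)$, attained at $z_0$. Choose $\zeta_*$ to maximize $|\Phi|$ on the circle $|z|=1-\min(\sqrt s,1/2)$. The maximum principle for $z\Phi(z)$ gives $|\zeta_*\Phi(\zeta_*)|\ge1$.

If $s\le1/4$, then $|z_0|\ge|\zeta_*|$ by \eqref{rho}. Since $e^{v_Q}$ is subharmonic on $\mathscr R\setminus\{O\}$, it follows that $|\Phi(\zeta_*)|\ge|\Phi(z_0)|\ge4-s$. Therefore $\varrho(\zeta_*)\le5s$ in this case.

Let $G(z,\zeta)=\log|(1-z\overline\zeta)/(z-\zeta)|$. As a function of $\zeta$, the sum $v_\zeta(z)+G(z,\zeta)+\log|\zeta|$ is harmonic in $U$ and equals $v_\zeta(z)$ on $T$. Hence
\begin{equation}\label{sweep}
\log|\Phi_*(z)|=v_{\zeta_*}(z)+G(z,\zeta_*)+\log|\zeta_*|,
\end{equation}
which also gives the extension across $T$.

We now prove \eqref{upper}. If $\varrho(\zeta)\ge1/(5C_0)$, it follows from \eqref{growth}. Otherwise $s\le\varrho(\zeta)<1/(5C_0)$, and by \eqref{harnack} Lemma 3.2 applies with
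$$\zeta_1=\zeta_*,\quad\zeta_2=\zeta,\quad s_1=5C_0s,\quad s_2=5C_0\varrho(\zeta),\quad\sigma_1=\sqrt s.$$
The function $v_\zeta(z)+G(z,\zeta)$ is harmonic in each variable in $U\setminus\{0\}$, and $\int G(z,\cdot)\,d\lambda_1\le\log9$ for all $z\in U$. Averaging in both variables, we see from \eqref{sweep} that $\log|\Phi_*(\zeta)|\le-I(\lambda_1,\lambda_2)+\log9$. Thus Lemma 3.2 gives \eqref{upper}.

For $|z|\le1/2$, inequality \eqref{lower} follows from \eqref{growth}. Let $|z|>1/2$. The function $\exp(v_z-v_Q)$ is the modulus of a holomorphic function in $U$ with a simple zero at $z$. By \eqref{robin}, its derivative at $z$ has modulus at least $(1-|z|^2)/|\Phi(z)|$. After composition with an automorphism of $U$ and normalization, this function is weakly univalent, again by the flux property. The lower bound in Lemma 3.1 gives
$$v_z-v_Q\ge\log\frac{(1-|z|^2)^2}{4|\Phi(z)|}\qquad\mbox{on }T.$$
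We integrate with respect to $\nu_*$. Since $\int v_z\,d\nu_*=\log|\Phi_*(z)|$ and $\int v_Q\,d\nu_*=\log|\zeta_*\Phi(\zeta_*)|\ge0$, we obtain \eqref{lower}. The lemma is proved.

\section{Proof of Theorem 1.1}

Fix $n>p$ and put
$$r=\frac{n-p}{n+p},\qquad W=\Phi^p\Phi_*.$$
For $1\le k\le p$ let $\kappa=\max(k,\sqrt p)$. The numbers $(p-\kappa+\vartheta)/(p+\kappa)$, $\vartheta\in\{1/2,1\}$, differ by at least $1/(4p)$. Let $\rho_k$ be one of them, chosen so that
\begin{equation}\label{separate}
|\rho_k-r|\ge\frac1{8p}.
\end{equation}
With $\sigma_k=1-\rho_k$ we have
\begin{equation}\label{radii}
\sigma_k\ge\frac1{2\sqrt p},\qquad \sigma_k\asymp\frac\kappa p,\qquad
\rho_k\asymp\frac{p-k+1}p.
\end{equation}
Put $e_k(z)=z^k-\zeta_*^k$ if $k<\sqrt p$, and $e_k(z)=z^k$ otherwise. By \eqref{growth}, the functions
$$d(\zeta)=\log\frac{M(|\zeta|)}{|\Phi(\zeta)|},\qquad d'(z)=\log\bigl(K(|z|)|\Phi(z)|\bigr)$$
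are nonnegative. We need two integral estimates and a bound for the Cauchy kernel.

\medskip
The first estimate is
\begin{equation}\label{first}
\frac1{\sigma_k}\int_{|\zeta|=\rho_k}(1+pd)\,|e_kW|\,|d\zeta|\le C\gamma_k.
\end{equation}
Write $\rho=\rho_k$, $\sigma=\sigma_k$ and $M=M(\rho)$. On the circle $|\zeta|=\rho$ we have
$$|\Phi_*(\zeta)|\le C\sigma^2\rho^{-1}(1+pd)^{3/2},\qquad
|\zeta-\zeta_*|\le C\sigma(1+pd)^{3/4}.$$
For $\rho\le1/2$ this follows from \eqref{growth}. For $\rho>1/2$ it follows from \eqref{upper}, because \eqref{rho} and \eqref{radii} give $\varrho\le2\sigma^2+Md\le C\sigma^2(1+pd)$.

Further, $(1+pd)^4|\Phi|^p\le CM^{p/2}|\Phi|^{p/2}$, and
$$|K(\rho e^{i\theta})|^{-1}=M-4\cos^2(\theta/2)\le Me^{-\rho\cos^2(\theta/2)}.$$
Hence Lemma 3.1 gives
$$\int_0^{2\pi}(1+pd)^4|\Phi(\rho e^{i\theta})|^p\,d\theta\le CM^p(p\rho)^{-1/2}.$$

If $k\ge\sqrt p$, the left side of \eqref{first} is therefore at most $C\sigma\rho^kM^p(p\rho)^{-1/2}$. By Stirling's formula,
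$$\rho^kM^p(p\rho)^{-1/2}\asymp
\frac{(2p+\vartheta)^{2p}}{(p-k+\vartheta)^{p-k}(p+k)^{p+k}\sqrt{p-k+1}}\asymp\binom{2p}{p-k}.$$
Since $\sigma\asymp k/p$, we obtain \eqref{first}.

If $k<\sqrt p$, we use $|e_k(\zeta)|\le k|\zeta-\zeta_*|$. Now $\rho\asymp1$, $\sigma\asymp p^{-1/2}$ and $M^p=(4+\sigma^2/\rho)^p\le C4^p$. The left side of \eqref{first} is at most $Ck4^pp^{-3/2}$. This is at most $C\gamma_k$, because $\binom{2p}{p-k}\ge c4^p/\sqrt p$ in this range. Thus \eqref{first} holds for all $k$.

\medskip
The second estimate is
\begin{equation}\label{second}
r^{-n}\int_0^{2\pi}\frac{1+pd'(re^{i\theta})}{|W(re^{i\theta})|}\,d\theta\le CrB_n.
\end{equation}
Put $\alpha=3(p-1)/4$, so that $\alpha\ge3/4$ and $\alpha\asymp p$. By \eqref{lower}, on $|z|=r$ we have
$$\frac{1+pd'}{|W|}\le CrK(r)^p(1+pd')e^{-(p-1)d'}\le CrK(r)^pe^{-\alpha d'}.$$
Lemma 3.1 gives
$$\int_0^{2\pi}e^{-\alpha d'}d\theta\le
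\int_{-\pi}^{\pi}\left(1+\frac{4r\sin^2(\theta/2)}{(1-r)^2}\right)^{-\alpha}d\theta
\le C\,\frac{1-r}{\sqrt{pr}}.$$
By Stirling's formula,
$$B_n=(1-r)\binom{n+p}{2p}\asymp r^{-n}K(r)^p\,\frac{1-r}{\sqrt{pr}},$$
and \eqref{second} follows.

\medskip
Next, for $|z|=r$ and $|\zeta|=\rho_k$,
\begin{equation}\label{kernel}
\frac1{|z-\zeta|}\le C\,\frac{(1+pd(\zeta))(1+pd'(z))}{\sigma_k\max(r,\rho_k)}.
\end{equation}
We again omit the index $k$. The inequality is clear if $r>2\rho$, and also if $r\le2\rho$ and $|z-\zeta|\ge\sigma\rho/8$. In the remaining case, consider the nonnegative harmonic function $h_2(z)=\log(4/|z\Phi(z)|)$ in $U$. We have
$$h_2(\zeta)=\log4-2\log(1+\rho)+d(\zeta),\qquad h_2(z)\ge\log4-d'(z).$$
Harnack's inequality in the disk with centre $\zeta$ and radius $\sigma$ gives $h_2(z)\le(1+\rho/2)h_2(\zeta)$. Consequently
$$\frac32d(\zeta)+d'(z)\ge2\log(1+\rho)-\rho\log2\ge\rho\log2.$$
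The right side of \eqref{kernel} is then at least a constant multiple of $p$, and \eqref{kernel} follows from \eqref{separate}.

\medskip
We can now finish the proof. Put
$$w_*=\sum_{k<\sqrt p}a_k\zeta_*^k,\qquad Y=(f-w_*)W.$$
The function $\log|Y|$ extends to $\mathscr R\setminus\{O\}$ as
$$y=\log|F-w_*|+pv_Q+v_{\nu_*}.$$
By Lemma 2.1 the singularities at $Q$ cancel. Thus $y$ is subharmonic, $e^y$ is continuous, and the Riesz measure of $y$ is at least $\nu_*$.

Since $W$ has a pole of order $p+1$, the principal part of $Y$ is $\Pi=\sum_{k=1}^pa_k\Pi_k$, where $\Pi_k$ is the principal part of $e_kW$. By Cauchy's formula,
\begin{equation}\label{cauchy}
\frac1{2\pi i}\int_{|\zeta|=\rho_k}\frac{e_k(\zeta)W(\zeta)}{z-\zeta}\,d\zeta=
\begin{cases}
\Pi_k(z),&|z|>\rho_k,\\
\Pi_k(z)-e_k(z)W(z),&0<|z|<\rho_k.
\end{cases}
\end{equation}
Hence Lemma 2.3 applies. Together with \eqref{first}, it shows that $H=Y-\Pi$ satisfies
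\begin{equation}\label{Hbound}
\max_{\overline U}|H|\le C\sum_{k=1}^p\gamma_k|a_k|.
\end{equation}

We estimate the $n$th coefficient of each term in the decomposition
$$f-w_*=\frac HW+\sum_{k=1}^pa_k\frac{\Pi_k}W.$$
By \eqref{second} and \eqref{Hbound}, the coefficient of $H/W$ has modulus at most $CrB_n\sum_k\gamma_k|a_k|$. The polynomial $e_k$ has degree less than $n$. In both cases of \eqref{cauchy}, the $n$th coefficient of $\Pi_k/W$ is therefore
$$\frac1{(2\pi i)^2}\int_{|z|=r}\int_{|\zeta|=\rho_k}
\frac{e_k(\zeta)W(\zeta)}{z^{n+1}W(z)(z-\zeta)}\,d\zeta\,dz.$$
By \eqref{first}, \eqref{second} and \eqref{kernel}, its modulus is at most $CrB_n\gamma_k/\max(r,\rho_k)$. Adding these bounds, we obtain
$$|a_n|\le CB_n\sum_{k=1}^p\frac r{\max(r,\rho_k)}\,\gamma_k|a_k|.$$
Finally, \eqref{radii} gives $\max(r,\rho_k)\ge c(n-k)/(n+p)$, so that
$$\frac r{\max(r,\rho_k)}\le C\,\frac{n-p}{n-k}\le C\,\frac{n^2-p^2}{n^2-k^2}.$$
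In view of \eqref{factor}, this is \eqref{main}. Theorem 1.1 is proved.

\section{Corollaries}

Our first corollary is a distortion theorem for arbitrary $p$-valent functions. For $z_0\in U$, define the numbers $a_k(z_0)$ by
$$f\left(\frac{z+z_0}{1+\overline z_0z}\right)=f(z_0)+\sum_{k=1}^\infty a_k(z_0)z^k,$$
and put $S(z_0)=\sum_{k=1}^p\gamma_k|a_k(z_0)|$.

\begin{corollary}
Let $f$ be $p$-valent in $U$, let $z,z_0\in U$, and suppose that $r:=|(z-z_0)/(1-\overline z_0z)|\ge1/2$. Then
$$|f(z)-f(z_0)|\le CS(z_0)K(r)^p,\qquad
(1-|z|^2)|f'(z)|\le CpS(z_0)K(r)^p.$$
For any $p$ and any prescribed moduli $|a_1(z_0)|,\dots,|a_p(z_0)|$, not all zero, both bounds are sharp as $r\to1$, up to the value of the absolute constant.
\end{corollary}
{\bf Proof.} By conformal invariance we may take $z_0=0$. Theorem 1.1 and \eqref{factor} give $|a_n|\le CS(0)B_n$ for $n>p$. Also $\gamma_k\ge1$, $K(r)\ge1$ and $(1-r^2)K'(r)/K(r)=M(r)\le9/2$. Summing the series for $f$ and $f'$ gives both inequalities.

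For the function \eqref{extremal}, formula \eqref{factor} shows that $a_n/B_n\to S(0)$ as $n\to\infty$. Hence $f(r)\sim S(0)K(r)^p$ and $(1-r^2)f'(r)\sim4pS(0)K(r)^p$ as $r\to1$. The corollary is proved.

\medskip
We can also determine the order of the constants in the theorems of Cartwright and Biernacki.

\begin{corollary}
The least admissible constants in \eqref{classical} satisfy
$$\frac12\binom{2p}p\le A_1(p)\le C\binom{2p}p,\qquad
\frac p{(p!)^2}\le A_2(p)\le\frac{Cp}{(p!)^2}.$$
\end{corollary}
{\bf Proof.} The identity $\gamma_k=\binom{2p-1}{p-k}-\binom{2p-1}{p-k-1}$ gives $\sum_{k=1}^p\gamma_k=\frac12\binom{2p}p$. Thus $|a_n|\le C\mu_p\binom{2p}pB_n$ for $n>p$. Summing over $n$ and using $p\le\binom{2p}p$ for the first $p$ terms, we obtain the upper bound for $A_1(p)$. The upper bound for $A_2(p)$ follows from
$$B_n=\frac{n\prod_{j=1}^{p-1}(n^2-j^2)}{(2p-1)!}\le\frac{n^{2p-1}}{(2p-1)!}.$$
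For the lower bounds, take the function \eqref{extremal} with $b_1=\dots=b_p=1$, and let $r\to1$ and $n\to\infty$, respectively. The corollary is proved.

\end{document}
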